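# Normalized Features for Real Analytic Approximation on Banach Spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** In finite dimensions, every continuous function is a uniform limit of real analytic functions. We study this approximation property on Banach spaces by means of a point-dependent dilation, the normalization behind robust signature moments. We prove that a separable or superreflexive space has the property if and only if it carries a separating analytic function. This settles the problem for $c_0$, where earlier results required uniform continuity. It also removes separability from Kurzweil's theorem of 1954, so that all Hilbert spaces are covered. As an application, we approximate every $C^1$ function on $\ell^2$ or $c_0$, together with its derivative, by analytic functions.

## 1 Introduction

Analytic approximation on an open subset $U$ of a real Banach space $X$ comes in two basic forms. Given a continuous tolerance $\varepsilon:U\to(0,\infty)$, one wants

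- **(A)** for a continuous map $f$, a real analytic map $g$ with $\|f-g\|<\varepsilon$;
- **(B)** for a $C^1$ function $f$, a real analytic function $g$ with $|f-g|+\|Df-Dg\|<\varepsilon$.

Analytic functions cannot be cut off. One therefore writes $g$ as a series in simple building blocks and shows that the series converges on a complex neighbourhood of each point.

**Example 1 (finite dimensions).** For $X=\mathbb R^d$, entire functions have two useful properties:

- (a) they approximate $f$, and its derivative in case (B), on each compact set;
- (b) all of them are holomorphic and bounded on every complex ball.

Whitney (1934) solved (A) and (B) by successive corrections along a compact exhaustion. Property (a) supplies the corrections, and (b) gives a common domain on which to sum them.

**Infinite-dimensional domains.** Kurzweil (1954) solved (A) on separable spaces with a *separating polynomial*, that is, a continuous polynomial that vanishes at $0$ and is bounded away from zero on the unit sphere. He also showed that (A) fails on $C[0,1]$, and on $\ell^p$ when $p$ is not an even integer.

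There is an obvious necessary condition. If the norm can be uniformly approximated by analytic functions, then $X$ has a *separating analytic function*: an analytic $q\ge0$ with $q(0)=0$ and $q(x)\geq1$ for $\|x\|\ge1$.

**Example 2.** The space $c_0$ has no separating polynomial, but $q(x)=\sum_{n\ge1}x_n^{2n}$ is a separating analytic function on it.

This leads to three questions which, to our knowledge, have remained open. Hájek and Johanis (2014) and Guirao et al. (2016) survey the subject and its problems.

1. Does (A) hold on $c_0$? Does it hold on every separable space with a separating analytic function?
2. Does (A) hold on non-separable Hilbert spaces?
3. Does (B) hold on $\ell^2$, or on $c_0$?

**Remark 3.** The closest results we know are the following. Fry (1998) and Cepedello Boiso and Hájek (2001) approximate *uniformly* continuous functions on $c_0$. The latter paper also treats other separable spaces whose separating function has a uniform radius of convergence.

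On separable spaces with a separating polynomial, Azagra et al. (2011) approximate a function and its derivative uniformly, provided the function is bounded and Lipschitz with uniformly continuous derivative. On the same spaces, Azagra et al. (2012) approximate Lipschitz functions with control of the Lipschitz constant. With $C^\infty$ in place of analytic approximants, Questions 2 and 3 were answered by Toruńczyk (1973) and Moulis (1971).

**What Goes Wrong Without Polynomials.** The natural building blocks are $q((x-x_n)/r_n)$, where $f$ is almost constant on the ball $B(x_n,r_n)$. For the function in Example 2, such a block is unbounded on every complex ball of radius larger than $r_n$ with a real centre, however far that centre is from $x_n$. If $f$ is uniformly continuous and $\varepsilon$ is constant, all the $r_n$ can be taken equal. In general $\inf_n r_n=0$, and the blocks have no common complex neighbourhood on which they are bounded. Property (b) of Example 1 is lost.

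### 1.1 Contribution

Chevyrev and Oberhauser (2022) meet a similar obstacle for signatures of paths: the natural monomials separate points but are unbounded. They replace a sequence of tensors $(\mathbf t^m)_m$ by its dilation $(\lambda^m\mathbf t^m)_m$, with a factor $\lambda$ that depends on the sample. The resulting features generate an algebra of bounded functions to which a Stone–Weierstrass argument applies.

We carry this idea over to Taylor series. If $q=\sum_m q_m$ near $0$, then $q(\lambda y)=\sum_m\lambda^mq_m(y)$, so a small factor $\lambda$ moves $y$ into the ball of convergence. We choose the factors recursively:
$$\lambda_0=1,\qquad \lambda_n(x)=\sigma_n\Big(q\big(\lambda_{n-1}(x)\,T_n(x)\big)\Big). \tag{1}$$
Here $\sigma_n$ is a steep analytic step and, in the simplest case, $T_n(x)=(x-x_n)/r_n$. We use these *normalized features* to prove the following.

- (a) On a separable space, (A) holds if and only if there is a separating analytic function (Theorem 15). In particular, (A) holds on $c_0$.
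- (b) The same equivalence holds on superreflexive spaces of any density (Theorem 19). In particular, (A) holds on every Banach space with a separating polynomial.
- (c) On a separable space, (B) holds if some separating analytic function is Lipschitz on bounded sets (Theorem 24). This includes $\ell^2$ and $c_0$.

Thus all three questions have a positive answer.

**A Common Domain of Holomorphy.** While $\lambda_{n-1}(x)$ is of order one, $\lambda_n(x)$ tests whether $x$ lies in the $n$-th ball. Once $x$ lies well inside one of the balls, the corresponding factor is tiny on a complex neighbourhood of $x$. Every later block is then evaluated close to the origin, and returns a tiny factor in turn. So all features extend to this one neighbourhood, however small the later radii are.

**Remark 4.** Besides the normalization, we borrow several ideas. The correction scheme in Section 4 is Whitney's. Sorting points by their large coordinates, as in Section 6, comes from Toruńczyk (1973) and Godefroy et al. (1983). Lemma 23 adapts the sup-partition technique of Fry (2004) and Hájek and Johanis (2010). Point-dependent dilations also occur in Banach space theory in the construction of analytic norms as Minkowski functionals (Deville et al., 1998).

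### 1.2 Outline

Section 2 recalls analytic and separating functions. Section 3 constructs the normalized features, and Section 4 proves an approximation theorem for the algebra they generate. Sections 5 and 6 apply it to separable and non-separable spaces. Section 7 treats derivatives. The Appendix contains a structural fact about superreflexive spaces.

### 1.3 Notation

| Symbol | Meaning |
|---|---|
| $X,Y,Z$ | real Banach spaces |
| $U$ | a non-empty open subset of $X$ |
| $B(x,r)$ | open ball in a real Banach space |
| $X_{\mathbb C}$ | complexification, normed so that $\max(\Vert x\Vert,\Vert y\Vert)\le\Vert x+iy\Vert\le\Vert x\Vert+\Vert y\Vert$ |
| $\vert F\vert_0(x)$, $\vert F\vert_1(x)$ | $\Vert F(x)\Vert$ and $\Vert F(x)\Vert+\Vert DF(x)\Vert$ |
| $\Vert F\Vert_{k,A}$ | $\sup_{x\in A}\vert F\vert_k(x)$ |
| $\theta$ | a fixed $C^\infty$ function $\mathbb R\to[0,1]$, equal to $0$ on $(-\infty,\frac14]$ and to $1$ on $[\frac12,\infty)$ |

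For scalar $u$ we have $|uF|_k\le|u|_k|F|_k$. All polynomials are continuous.

## 2 Analytic Functions on Banach Spaces

**Definition 5.** A map $F:U\to Y$ is *analytic* if, near each point, it is the restriction of a bounded holomorphic map from a ball in $X_{\mathbb C}$ to $Y_{\mathbb C}$. A map $X\to Y$ is *entire* if it extends to a holomorphic map on $X_{\mathbb C}$ that is bounded on bounded sets.

Analyticity is equivalent to local expansion in a uniformly convergent series of homogeneous polynomials. We use the following standard facts (Hájek and Johanis, 2014, Chapter 1).

- Both classes are closed under composition, and polynomials are entire.
- A uniform limit of holomorphic maps on a ball is holomorphic, and the derivatives converge as well.
- By Cauchy's estimates, an entire map has bounded derivative on bounded sets. Likewise, the Taylor polynomials of an analytic map converge in $\|\cdot\|_{1,B}$ on a small ball $B$.

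**Definition 6.** A *separating analytic function* on $X$ is an analytic $q:X\to[0,\infty)$ with $q(0)=0$ and $q(x)\ge1$ whenever $\|x\|\ge1$.

By scaling, the existence of such a function does not depend on the choice of equivalent norm. The next lemma relates the definition to the other customary hypotheses.

**Lemma 7.**

1. *Suppose $p:X\to\mathbb R$ is analytic, $p(0)=0$ and $\inf_{\|x\|=1}|p(x)|>0$. Then $X$ has a separating analytic function, which is a polynomial if $p$ is one.*
2. *Suppose $X$ has an equivalent norm that is analytic on $X\setminus\{0\}$. Then $X$ has a separating analytic function that is Lipschitz on bounded sets.*

*Proof.* For (1), assume $|p|\ge1$ on the unit sphere and put $q(x)=\int_0^1(Dp(tx)x)^2\,dt$. For $\|x\|\ge1$,
$$1\le|p(x/\|x\|)|\le\int_0^1|Dp(tx)x|\,dt\le q(x)^{1/2}.$$
To see that $q$ is analytic at $x$, cover the segment $[0,x]$ by finitely many balls on which $Dp$ has a bounded holomorphic extension, and split the integral accordingly.

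For (2), let $\|\cdot\|$ be the analytic norm and write $X=\mathbb Re\oplus H$ with $\|e\|=1$ and $H$ closed. The function $te+h\mapsto t^2+(\|e+h\|-1)^2$ is analytic and Lipschitz on bounded sets. It vanishes at $0$ and tends to infinity with the norm. Rescale its argument. ∎

## 3 A Common Domain of Holomorphy by Normalization

Throughout Sections 3 and 4 we fix $U\subset X$, an order $k\in\{0,1\}$, and a separating analytic function $q$ on an auxiliary space $Z$. If $k=1$, we assume that $q$ is Lipschitz on bounded sets. We also fix $c\in(0,1)$ such that
$$q\text{ extends holomorphically to }\{z\in Z_{\mathbb C}:\|z\|<c\},\text{ with }|q|\le\tfrac12\text{ there.} \tag{2}$$

### 3.1 Atlases

**Definition 8.** An *atlas* of $U$ is a sequence of entire maps $T_n:X\to Z$, $n\ge1$, such that

- each *chart* $O_n=\{x\in X:\|T_n(x)\|<4\}$ is a bounded subset of $U$;
- the *cores* $\{x\in X:\|T_n(x)\|<c\}$ cover $U$.

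**Example 9 (ball atlases).** Let $X$ be separable and $Z=X$. For each $x\in U$ choose $r_x>0$, as small as we like, with $B(x,4r_x)\subset U$. By the Lindelöf property, a sequence $B(x_n,cr_n)$ of the balls $B(x,cr_x)$ covers $U$. Then $T_n(x)=(x-x_n)/r_n$ is an atlas with charts $B(x_n,4r_n)$.

### 3.2 Normalization

Fix an atlas. Choose a nondecreasing sequence $M_n$ with $O_n\subset B(0,M_n-1)$, and put
$$K_n=\sup\{\|T_n(z)\|:z\in X_{\mathbb C},\ \|z\|\le M_n\}<\infty .$$
Next choose integers $m_n\ge5$ so large that $\eta_n:=2^{1-m_n}$ satisfies
$$2\eta_nK_{n+1}<c. \tag{3}$$
Let $\sigma_n(t)=t^{m_n}/(1+t^{m_n})$. This function is analytic on a neighbourhood of $[0,\infty)$. On $[0,\infty)$ it has values in $[0,1]$ and bounded derivative. Moreover,
$$\sigma_n(t)\ge\tfrac12\ \text{ for real }t\ge1,\qquad|\sigma_n(t)|\le\eta_n\ \text{ for complex }|t|\le\tfrac12. \tag{4}$$

**Definition 10.** The *normalized features* of the atlas are the functions $\lambda_n:X\to[0,1]$ defined by (1).

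**Proposition 11.**

1. *Each $\lambda_n$ is analytic on $X$, and $\|\lambda_n\|_{k,A}<\infty$ for every bounded $A\subset X$.*
2. *If $\lambda_{n-1}(x)\ge\frac14$ and $\lambda_n(x)<\frac12$, then $x\in O_n$.*
3. *For each $x\in U$ there are an index $l(x)\geq1$ and an open ball $\Omega_x\subset X_{\mathbb C}$, centred at $x$ and of radius at most $1$, to which all the $\lambda_n$ extend holomorphically. On $\Omega_x$,*
$$|\lambda_n|\le2\ \text{ for all }n,\qquad|\lambda_n|\le\tfrac18\ \text{ for }n\ge l(x).$$

*Proof.* Part (1) follows by induction and the chain rule.

For (2), the inequality $\lambda_n(x)<\frac12$ and (4) give $q(\lambda_{n-1}(x)T_n(x))<1$. Hence $\lambda_{n-1}(x)\|T_n(x)\|<1$, and so $\|T_n(x)\|<4$.

For (3), choose $l=l(x)$ with $\|T_l(x)\|<c$. Since $0\le\lambda_{l-1}(x)\le1$, (2) and (4) give $\lambda_l(x)\le\eta_l$. Choose $\Omega_x$ so small that the finitely many functions $\lambda_1,\dots,\lambda_l$ extend to it with modulus at most $2$, and $|\lambda_l|\le2\eta_l$ on it. As $x\in O_l$, every $z\in\Omega_x$ satisfies $\|z\|\le M_l$.

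Suppose that $n\ge l$ and that $\lambda_n$ extends to $\Omega_x$ with $|\lambda_n|\le2\eta_n$. By (3),
$$\|\lambda_n(z)T_{n+1}(z)\|\le2\eta_nK_{n+1}<c\qquad(z\in\Omega_x).$$
By (2) and (4), formula (1) therefore defines a holomorphic extension of $\lambda_{n+1}$ to the same ball, with $|\lambda_{n+1}|\le\eta_{n+1}$. The claim follows by induction, since $2\eta_n\le\frac18$. ∎

### 3.3 A Partition of Unity

The normalized features still distinguish the charts. For $n\geq1$ define
$$\psi_n=\theta(\lambda_1)\cdots\theta(\lambda_{n-1})\,\big(1-\theta(\lambda_n)\big). \tag{5}$$

**Corollary 12.** *The $\psi_n$ form a locally finite $C^\infty$ partition of unity on $U$. Both $\psi_n$ and $D\psi_n$ vanish outside $O_n$, and $\|\psi_n\|_{k,U}<\infty$.*

*Proof.* We have $\sum_{i\le n}\psi_i=1-\prod_{i\le n}\theta(\lambda_i)$. Near $x\in U$ the factor $\theta(\lambda_{l(x)})$ vanishes. So, near $x$, we have $\psi_n=0$ for $n>l(x)$ and $\sum_n\psi_n=1$.

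If $\psi_n(x)\ne0$, then $\lambda_{n-1}(x)>\frac14$ and $\lambda_n(x)<\frac12$, whence $x\in O_n$. Since $\psi_n\ge0$, its derivative vanishes wherever $\psi_n$ does. The last claim follows from Proposition 11(1), because $O_n$ is bounded. ∎

## 4 Universality of the Normalized Features

We now replace the smooth functions of the features in (5) by polynomials.

### 4.1 The Feature Algebra

Let $\mathcal A_0$ be the algebra of real polynomials in finitely many of the $\lambda_n$. Let $\mathcal A$ be the space of finite sums $\sum_i u_ib_i$ with $u_i\in\mathcal A_0$ and $b_i:X\to Y$ entire.

By Proposition 11, each $G$ in $\mathcal A_0$ or $\mathcal A$ has $\|G\|_{k,A}<\infty$ for bounded $A$, and extends holomorphically to every $\Omega_x$. Put
$$[G]_n=\sup\big\{\|G(z)\|:z\in\Omega_x,\ x\in U,\ l(x)\le n,\ \|x\|\le n\big\},$$
with $\sup\emptyset=0$. Then $[G]_n<\infty$, because every feature is bounded by $2$ on every $\Omega_x$. This is the substitute for property (b) in Example 1.

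We also need an exhaustion of $U$. For $n\geq1$ let $a_n=\frac14-\frac1{16n}$, so that $\frac18<a_n<a_{n+1}<\frac14$. Choose smooth functions $\theta_n:\mathbb R\to[0,1]$ equal to $0$ on $(-\infty,a_n]$ and to $1$ on $[a_{n+1},\infty)$. Define
$$W_n=\Big\{x\in X:\min_{1\le i\le n}\lambda_i(x)<a_n\Big\},\qquad\chi_n=\prod_{i=1}^n\theta_n(\lambda_i).$$

**Lemma 13.**

1. *The sets $W_n$ are open and increase to $U$, and $W_n\subset O_1\cup\dots\cup O_n$.*
2. *On $W_n$ we have $\chi_n=0$. Outside $W_{n+1}$ we have $\chi_n=1$ and $D\chi_n=0$.*
3. *For every $\eta>0$ there is $\tilde\chi\in\mathcal A_0$ with $\|\tilde\chi-\chi_n\|_{k,W_{n+2}}<\eta$ and $[\tilde\chi]_n<\eta$.*

*Proof.* If $x\in W_n$, apply Proposition 11(2) to the first $i$ with $\lambda_i(x)<\frac12$. This gives $x\in O_i$ with $i\le n$. Conversely, every $x\in U$ lies in $W_{l(x)}$. This proves (1). Part (2) is immediate, since $1$ is the maximal value of $\chi_n$.

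For (3), first choose a real polynomial $P$ that is close to $\prod_{i<n}\theta_n(t_i)$ in $C^1([0,1]^{n-1})$. Next consider the compact set
$$S=\{t\in\mathbb C:|t|\le\tfrac18\}\cup[0,1],$$
whose complement is connected. The function equal to $0$ on the disc and to $\theta_n'$ on $[0,1]$ is continuous on $S$ and holomorphic in its interior. By Mergelyan's theorem (Rudin, 1987, Theorem 20.5), it is a uniform limit of polynomials on $S$. By symmetry, these can be taken with real coefficients.

Integrating from $0$, we obtain real polynomials $Q$ that are arbitrarily close to $\theta_n$ in $C^1([0,1])$ and arbitrarily small on the disc. Put
$$\tilde\chi=P(\lambda_1,\dots,\lambda_{n-1})\,Q(\lambda_n).$$
The first estimate follows from Proposition 11(1), as $W_{n+2}$ is bounded. For the second, Proposition 11(3) gives
$$[\tilde\chi]_n\le\max_{|t_i|\le2}|P|\cdot\max_{|t|\le1/8}|Q|,$$
and $Q$ is chosen after $P$. ∎

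### 4.2 The Approximation Theorem

**Theorem 14.** *Let $b_n:X\to Y$ be arbitrary entire maps, and let $h=\sum_n\psi_nb_n$ on $U$. Let $\varepsilon:U\to(0,\infty)$ be bounded away from zero on each chart. Then there is an analytic $g:U\to Y$ with $|g-h|_k<\varepsilon$ on $U$.*

*Proof.* **Construction.** On the open set $W_n$ we have $h=\sum_{i\le n}\psi_ib_i$. Each $\psi_i$ is a smooth function of $(\lambda_1,\dots,\lambda_i)\in[0,1]^i$. By the Weierstrass theorem in $C^1$, the map $h$ is therefore a limit of elements of $\mathcal A$ in $\|\cdot\|_{k,W_n}$.

Let $C_n=1+\|\chi_n\|_{k,W_{n+1}}$. By Lemma 13(1) we can choose $\delta_n>0$ with
$$\delta_{n+1}\le\tfrac12\delta_n,\qquad4C_n\delta_n<\inf_{W_{n+1}}\varepsilon.$$
Pick $G_n\in\mathcal A$ with $\|G_n-h\|_{k,W_{n+1}}\le\delta_n$. Define $g_n\in\mathcal A$ recursively by
$$g_1=G_1,\qquad g_{n+1}=g_n+\tilde\chi_n\,(G_{n+1}-g_n).$$
Here $\tilde\chi_n\in\mathcal A_0$ is chosen after $g_n$, by Lemma 13(3), so that $e_n:=(\tilde\chi_n-\chi_n)(G_{n+1}-g_n)$ and the increment satisfy
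$$\|e_n\|_{k,W_{n+2}}\le\delta_{n+1},\qquad[g_{n+1}-g_n]_n\le2^{-n}. \tag{6}$$
This is possible because $\|G_{n+1}-g_n\|_{k,W_{n+2}}$ and $[G_{n+1}-g_n]_n$ are finite.

**Analyticity.** Fix $x\in U$. By (6), we have $\|g_{n+1}-g_n\|\le2^{-n}$ on $\Omega_x$ for all $n\ge\max(l(x),\|x\|)$. So $g_n$ converges uniformly on $\Omega_x$. The limit $g$ is analytic on $U$, and $Dg_n(x)\to Dg(x)$.

**The error.** Write $E_n=g_n-h$. Then
$$E_{n+1}=(1-\chi_n)E_n+\chi_n(G_{n+1}-h)+e_n. \tag{7}$$
Let $j\ge1$ be the least index with $x\in W_{j+1}$.

We first claim that $|E_j|_k(x)\le2\delta_j$. For $j=1$ this holds by the choice of $G_1$. For $j\ge2$ we have $x\notin W_j$, so $\chi_{j-1}(x)=1$ and $D\chi_{j-1}(x)=0$. The claim then follows from (6) and (7) with $n=j-1$.

Next, (7) with $n=j$ gives
$$|E_{j+1}|_k(x)\le2C_j\delta_j+C_j\delta_{j+1}+\delta_{j+1}.$$
For $n\ge j+1$, the function $\chi_n$ vanishes near $x$, so $|E_{n+1}|_k(x)\le|E_n|_k(x)+\delta_{n+1}$. Summing these bounds,
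$$|g-h|_k(x)\le2C_j\delta_j+\tfrac12C_j\delta_j+\delta_j\le4C_j\delta_j<\varepsilon(x).\qquad∎$$

## 5 Approximation on Separable Spaces

For a separable space it is enough to use a ball atlas and constant maps $b_n$.

**Theorem 15.** *For a separable real Banach space $X$, the following are equivalent.*

1. *$X$ has a separating analytic function.*
2. *Every continuous $f:X\to\mathbb R$ is a uniform limit of analytic functions on $X$.*
3. *For every open $U\subset X$, every Banach space $Y$, and all continuous $f:U\to Y$ and $\varepsilon:U\to(0,\infty)$, there is an analytic $g:U\to Y$ with $\|f-g\|<\varepsilon$.*

*Proof.* Clearly (3) implies (2). If (2) holds, take an analytic $g$ within $\frac14$ of the norm. Then $4(g-g(0))^2$ is separating, so (1) holds. These two implications do not use separability.

Assume (1). By Example 9, there is a ball atlas such that, on each chart $O_n$,
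$$\varepsilon>\tfrac12\varepsilon(x_n),\qquad\|f-f(x_n)\|<\tfrac14\varepsilon(x_n).$$
By Corollary 12, the map $h=\sum_n\psi_nf(x_n)$ satisfies $\|h-f\|<\varepsilon/2$. Apply Theorem 14 with $k=0$ and tolerance $\varepsilon/2$. ∎

**Corollary 16.** *Statement (3) of Theorem 15 holds for $c_0$ and for every separable space with an equivalent analytic norm. In particular, it holds for all separable polyhedral spaces, including $C(K)$ with $K$ countable and compact.*

*Proof.* Use Example 2 and Lemma 7(2). Every separable polyhedral space has an equivalent norm that is analytic away from $0$ (Deville et al., 1998). ∎

## 6 Approximation on Non-separable Spaces

A non-separable space cannot be covered by countably many small balls. However, Definition 8 allows the centre of a ball to be an entire function of $x$. A single chart can then deal with uncountably many balls at once.

**Definition 17.** A Banach space $X$ has *summable coordinates* if there are $p\in[1,\infty)$, functionals $(e_\gamma)_{\gamma\in\Gamma}$ in $X^*$, and separable subspaces $X_\gamma\subset X$ such that, for every $x\in X$,
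$$\sum_\gamma|e_\gamma(x)|^p\le\|x\|^p,\qquad x\in\overline{\operatorname{span}}\bigcup_{\gamma:\,e_\gamma(x)\ne0}X_\gamma .$$

An orthonormal basis provides summable coordinates on a Hilbert space, with $p=2$. Appendix A shows that every superreflexive space has them.

Suppose that $q_X$ is a separating analytic function on $X$. In this section we take $Z=X\oplus\mathbb R^3$, normed by $\max(\|y\|,|t_1|,|t_2|,|t_3|)$, and
$$q(y,t)=q_X(y)+t_1^2+t_2^2+t_3^2.$$
This function is separating on $Z$. Let $c$ be as in (2).

**Lemma 18.** *Suppose that $X$ has summable coordinates, and let $f:U\to Y$ and $\varepsilon:U\to(0,\infty)$ be continuous. Then there are an atlas of $U$ and entire maps $b_n:X\to Y$ such that, on each chart $O_n$, the function $\varepsilon$ is bounded away from zero and $\|b_n-f\|<\varepsilon/2$.*

*Proof.* **The maps.** For finite $F\subset\Gamma$, let $X_F$ be the closed span of $\bigcup_{\gamma\in F}X_\gamma$, with $X_\emptyset=\{0\}$. Fix a dense sequence $(a_{F,j})_{j\geq1}$ in $X_F$.

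We construct one pair $(T,b)$ for each choice of integers $m\ge0$, $j\ge1$, $N\ge1$, $d\ge p/2$ and rational $\alpha>0$. There are countably many such choices. Write $a_F=a_{F,j}$. Let $\mathcal F$ be the family of $m$-element sets $F\subset\Gamma$ such that

- $B(a_F,5/N)\subset U$, $\ \|a_F\|\le N$ and $\|f(a_F)\|\le N$;
- $\varepsilon>1/N$ and $\|f-f(a_F)\|<\varepsilon/4$ on $B(a_F,5/N)$.

Define
$$v_\gamma(x)=1-\exp\big(-(e_\gamma(x)/\alpha)^{2d}\big)\in[0,1],\qquad v_F=\prod_{\gamma\in F}v_\gamma .$$
The map $v=(v_\gamma)_\gamma:X\to\ell^1(\Gamma)$ is entire. Indeed, since $2d\ge p$, the $n$-th term of the exponential series is a polynomial into $\ell^1(\Gamma)$, of norm at most $(2\|z\|/\alpha)^{2dn}/n!$ at $z\in X_{\mathbb C}$. The maps
$$a=\sum_{F\in\mathcal F}v_F\,a_F,\qquad b=\sum_{F\in\mathcal F}v_F\,f(a_F),\qquad w=\sum_{F\in\mathcal F}v_F$$
are continuous polynomials of $v\in\ell^1(\Gamma)$, because their coefficients are bounded. Hence they are entire functions of $x$. With $\delta=(m+1)^{-m}/(100N^2)$, define the entire map
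$$T=\Big(N(x-a),\ \ \delta^{-1}\sum_\gamma v_\gamma(1-v_\gamma),\ \ \delta^{-1}\Big(\sum_\gamma v_\gamma-m\Big),\ \ 8(w-1)\Big).$$

**The charts.** Suppose that $\|T(x)\|<4$, and let $F=\{\gamma:v_\gamma(x)>\frac12\}$. All quantities below are evaluated at $x$. The second component of $T$ gives
$$\|v-\mathbf 1_F\|_{\ell^1}\le2\sum_\gamma v_\gamma(1-v_\gamma)<8\delta .$$
The third component then gives $\big||F|-m\big|<12\delta<1$, so $|F|=m$. Since $\|v\|_{\ell^1}\le m+1$, telescoping the tensor powers yields
$$\sum_{|F'|=m}\big|v_{F'}-\mathbf 1_{\{F'=F\}}\big|\le\big\|v^{\otimes m}-\mathbf 1_F^{\otimes m}\big\|_{\ell^1(\Gamma^m)}\le8\delta(m+1)^m<\frac1{10N^2}. \tag{8}$$
The fourth component gives $w>\frac12$. By (8), this forces $F\in\mathcal F$. Using (8) again,
$$\|a(x)-a_F\|<\frac1{10N},\qquad\|b(x)-f(a_F)\|<\frac1{10N}.$$
The first component of $T$ now shows that $x\in B(a_F,5/N)$. Consequently $x\in U$, $\|x\|\le N+5$ and $\varepsilon(x)>1/N$. Moreover,
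$$\|b(x)-f(x)\|<\tfrac1{10}\varepsilon(x)+\tfrac14\varepsilon(x)<\tfrac12\varepsilon(x).$$

**The cores.** Let $x\in U$. Choose $N$ so large that $B(x,6/N)\subset U$ and, for all $y,y'$ in this ball,
$$\|y\|\le N,\quad\|f(y)\|\le N,\quad\varepsilon(y)>1/N,\quad\|f(y)-f(y')\|<\varepsilon(y)/4 .$$
By Definition 17, there is a finite set $F_0\subset\{\gamma:e_\gamma(x)\ne0\}$ with $\operatorname{dist}(x,X_{F_0})<c/N$.

Only finitely many of the numbers $|e_\gamma(x)|$ exceed any positive level. So there is a rational $\alpha>0$ that differs from all of them and is smaller than those indexed by $F_0$. Let $F=\{\gamma:|e_\gamma(x)|>\alpha\}\supset F_0$ and $m=|F|$. Choose $j$ with $\|x-a_{F,j}\|<c/N$. Then $F\in\mathcal F$.

Now let $d\to\infty$. By dominated convergence, $v(x)\to\mathbf 1_F$ in $\ell^1(\Gamma)$. Therefore
$$T(x)\to\big(N(x-a_F),0,0,0\big),$$
which has norm less than $c$. Thus $x$ lies in a core. Enumerating the pairs $(T,b)$ completes the proof. ∎

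**Theorem 19.** *The three statements of Theorem 15 are equivalent for every Banach space with summable coordinates, and in particular for every superreflexive space.*

*Proof.* Only the implication from (1) to (3) remains. Take the atlas and the maps $b_n$ from Lemma 18. By Corollary 12, $h=\sum_n\psi_nb_n$ satisfies $\|h-f\|<\varepsilon/2$. Apply Theorem 14 with $k=0$ and tolerance $\varepsilon/2$. The last assertion follows from Proposition 25. ∎

**Corollary 20.** *Statement (3) of Theorem 15 holds for every Banach space with a separating polynomial. In particular, it holds for every Hilbert space, and for $L^p(\mu)$ with $p$ an even integer and $\mu$ any measure.*

*Proof.* By Lemma 7(1), there is a polynomial $q$ as in Definition 6. Then $1-\theta(q)$ is a nonzero function with bounded support and Lipschitz derivative. Every Banach space that carries such a function is superreflexive (Fabian et al., 1983; Deville et al., 1993, Chapter V). Apply Theorem 19. ∎

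## 7 Application: Approximating Derivatives

We now use the case $k=1$ of Theorem 14, with $Z=X$ and $Y=\mathbb R$. In Proposition 22 and Lemma 23, $X$ is separable and has a separating analytic function $q$ that is Lipschitz on bounded sets.

### 7.1 Local Limits of Polynomials

**Definition 21.** Let $\mathcal P(U)$ be the set of $C^1$ functions $u:U\to\mathbb R$ such that each point of $U$ lies in a ball $B\subset U$ on which $u$ is a limit of polynomials in $\|\cdot\|_{1,B}$.

This is a local condition, and analytic functions satisfy it. If $u_1,\dots,u_m\in\mathcal P(U)$ and $\Theta\in C^1(\mathbb R^m)$, then $\Theta(u_1,\dots,u_m)\in\mathcal P(U)$. To see this, note that the $u_i$ and their derivatives are bounded on a small ball, and approximate $\Theta$ in $C^1$ by polynomials on a compact box. In particular, the functions $\psi_n$ belong to $\mathcal P(U)$.

**Proposition 22.** *For $u\in\mathcal P(U)$ and continuous $\varepsilon:U\to(0,\infty)$, there is an analytic $g$ with $|g-u|_1<\varepsilon$.*

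*Proof.* Choose a ball atlas such that, on each chart $O_n$, the function $u$ is a limit of polynomials in $\|\cdot\|_{1,O_n}$ and $\varepsilon_n:=\inf_{O_n}\varepsilon>0$. Choose polynomials $b_n$ with
$$\|\psi_n\|_{1,U}\,\|b_n-u\|_{1,O_n}\le2^{-n-1}\varepsilon_n .$$
Then $h=\sum_n\psi_nb_n$ satisfies $|h-u|_1\le\varepsilon/2$, since $h-u=\sum_n\psi_n(b_n-u)$. Apply Theorem 14 with tolerance $\varepsilon/2$. ∎

### 7.2 Lipschitz Functions

**Lemma 23.** *There is a constant $L$ with the following property. For every Lipschitz $f:X\to\mathbb R$ and every $\eta>0$, there is $u\in\mathcal P(X)$ with $|u-f|\le\eta$ and $\operatorname{Lip}u\le L\operatorname{Lip}f$.*

*Proof.* By scaling the domain and the range, it suffices to treat a $1$-Lipschitz $f$ and to obtain $|u-f|\le L$ and $\operatorname{Lip}u\le L$.

**A substitute for the norm.** The function $\beta=1-\theta(q/2)\in\mathcal P(X)$ equals $1$ on $B(0,c)$ and $0$ outside $B(0,1)$. It has a finite Lipschitz constant $L_0$. Define the locally finite sum
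$$\nu(y)=\sum_{j\ge0}2^{j+1}\big(1-\beta(2^{-j}y)\big).$$
The derivative of the $j$-th term has norm at most $2L_0$, and vanishes unless $c2^j\le\|y\|<2^j$. So $\nu\in\mathcal P(X)$ is Lipschitz with constant $L_1=2L_0(1+\log_2(1/c))$. If $2^j\le\|y\|<2^{j+1}$, then the $j$-th term exceeds $\|y\|$. Hence, for all $y$,
$$\|y\|-1\le\nu(y)\le L_1\|y\| .$$

**A smooth maximum.** Let $\omega_\delta$ be the convolution of $|t|$ with an even smooth probability density supported in $[-\delta,\delta]$, and put
$$\mu_\delta(a,b)=\tfrac12\big(a+b+\omega_\delta(a-b)\big).$$
Then $\max(a,b)\le\mu_\delta(a,b)\le\max(a,b)+\delta/2$, and $\mu_\delta(a,b)=\max(a,b)$ when $|a-b|\ge\delta$. The partial derivatives of $\mu_\delta$ are nonnegative and sum to $1$.

For a sequence of Lipschitz functions $u_n\in\mathcal P(X)$, set $u_1^*=u_1$ and $u_n^*=\mu_{2^{-n}}(u_{n-1}^*,u_n)$ for $n\geq2$. Then $u_n^*\in\mathcal P(X)$, and
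$$\max_{i\le n}u_i\le u_n^*\le\max_{i\le n}u_i+\tfrac14,\qquad\operatorname{Lip}u_n^*\le\max_{i\le n}\operatorname{Lip}u_i .$$

**The approximant.** Let $(x_n)$ be dense in $X$ and $\beta_n=\beta(\cdot-x_n)$. Put $\pi_1=0$ and $\pi_n=\theta(\beta_{n-1}^*)$ for $n\ge2$. With $K=L_1+3$, define
$$u_n(x)=f(x_n)-\nu(x-x_n)-K\pi_n(x).$$
These functions have a common Lipschitz constant that depends only on $q$, $c$ and $\theta$. They also satisfy $u_n\le f+1-K\pi_n$.

Fix $l$ and $x\in B(x_l,c)$. Let $i\le l$ be the first index with $\beta_i(x)>0$. Then $\|x-x_i\|<1$ and $\pi_i(x)=0$, so
$$u_i(x)\ge f(x)-1-L_1.$$
For $n>l$ we have $\pi_n(x)=1$, and therefore
$$u_{n-1}^*(x)-u_n(x)\ge K-2-L_1=1 .$$
It follows that $u_n^*=u_l^*$ on $B(x_l,c)$ for all $n\ge l$. These balls cover $X$, so $u=\lim_nu_n^*$ belongs to $\mathcal P(X)$. It has the same Lipschitz bound as the $u_n$, and $f-1-L_1\le u\le f+\frac54$. ∎

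### 7.3 Fine Approximation in $C^1$

**Theorem 24.** *For a separable real Banach space $X$, the following are equivalent.*

1. *$X$ has a separating analytic function that is Lipschitz on bounded sets.*
2. *There is a constant $C$ such that every Lipschitz $f:X\to\mathbb R$ is a uniform limit of analytic functions $g$ with $\operatorname{Lip}g\le C\operatorname{Lip}f$.*

*If they hold, then for every open $U\subset X$, every $f\in C^1(U,\mathbb R)$ and every continuous $\varepsilon:U\to(0,\infty)$, there is an analytic $g:U\to\mathbb R$ with*
$$|f-g|+\|Df-Dg\|<\varepsilon\quad\text{on }U.$$
*In particular, this applies to $\ell^2$, to $c_0$, and to every separable space with a separating polynomial or an equivalent analytic norm.*

*Proof.* If (2) holds, take a Lipschitz analytic $g$ within $\frac14$ of the norm. Then $4(g-g(0))^2$ satisfies (1). Conversely, Lemma 23 and Proposition 22 show that (1) implies (2), with $C=L+1$.

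Now assume (1), and let $f\in C^1(U,\mathbb R)$. Choose a ball atlas such that, on each chart $O_n$,
$$\varepsilon>\varepsilon_n:=\tfrac12\varepsilon(x_n),\qquad\|Df-Df(x_n)\|\le\tau_n:=\frac{\varepsilon_n}{4(L+1)} .$$
The function $x\mapsto f(x)-Df(x_n)x$ is $\tau_n$-Lipschitz on the ball $O_n$. Extend it to $X$ with the same constant, approximate the extension by Lemma 23, and add the linear part back. This gives $f_n\in\mathcal P(X)$ such that, on $O_n$,
$$\|\psi_n\|_{1,U}\,|f_n-f|\le2^{-n-2}\varepsilon_n,\qquad\|Df_n-Df\|\le(L+1)\tau_n=\tfrac14\varepsilon_n .$$
The locally finite sum $u=\sum_n\psi_nf_n$ belongs to $\mathcal P(U)$. At $x\in U$ it satisfies
$$|u-f|_1\le\sum_{n:\,x\in O_n}\Big(\|\psi_n\|_{1,U}\,|f_n-f|+\psi_n\|Df_n-Df\|\Big)\le\tfrac14\varepsilon+\tfrac14\varepsilon .$$
Apply Proposition 22 with tolerance $\varepsilon/2$.

The final assertion follows from Lemma 7 and the existence of an equivalent analytic norm on $c_0$ (Deville et al., 1998). ∎

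## 8 Summary

A point-dependent dilation turns one separating analytic function into a sequence of features that share a complex neighbourhood of each point and are bounded there. Polynomials in these features then play the part of entire functions in Whitney's argument. This yields analytic approximation of

- continuous maps on every separable space with a separating analytic function, including $c_0$;
- continuous maps on every space with a separating polynomial, including all Hilbert spaces;
- real-valued $C^1$ functions and their derivatives on $\ell^2$, on $c_0$, and on all separable spaces with an analytic norm.

Two questions are not settled here.

**General non-separable spaces.** We do not know whether a separating analytic function suffices without summable coordinates. A positive answer would also produce smooth partitions of unity on every space with such a function.

**Higher derivatives.** The reduction in Section 7 rests on extending and approximating Lipschitz functions. It does not give approximation of second derivatives, even on $\ell^2$.

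## Appendix A. Summable Coordinates on Superreflexive Spaces

We use two published results.

**Renorming** (Pisier, 1975). A superreflexive space has an equivalent norm such that, for some $p\ge2$ and $\kappa>0$, and for all $x,y$,
$$\Big\|\frac{x+y}2\Big\|^p+\kappa\Big\|\frac{x-y}2\Big\|^p\le\frac{\|x\|^p+\|y\|^p}2 . \tag{9}$$

**Projectional resolutions** (Amir and Lindenstrauss, 1968; Deville et al., 1993, Chapter VI). Let $X$ be reflexive with uncountable density character $\mu$. Then there are norm-one projections $(P_\xi)_{\omega\le\xi\le\mu}$ such that

- $P_\mu=\mathrm{id}$, and $P_\xi P_\zeta=P_\zeta P_\xi=P_\xi$ for $\xi\le\zeta$;
- the density character of $P_\xi X$ is at most the cardinality of $\xi$;
- $\xi\mapsto P_\xi x$ is norm continuous for each $x$.

**Proposition 25.** *Every superreflexive space has summable coordinates.*

*Proof.* After rescaling the functionals, the property is invariant under equivalent norms. We show by induction on the density character that every space satisfying (9) has summable coordinates with exponent $p$. Note that (9) passes to closed subspaces and implies reflexivity.

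If $X$ is separable, take a sequence $x_n^*$ in the dual unit ball that separates points. Put $e_n=2^{-n}x_n^*$ and $X_n=X$.

Otherwise, let $(P_\xi)$ be a projectional resolution. For a norm-one projection $P$ we have $\|Py\|\le\|(y+Py)/2\|$. So (9), applied to $y$ and $Py$, gives
$$\kappa'\|y-Py\|^p\le\|y\|^p-\|Py\|^p,\qquad\kappa'=\min(1,2^{1-p}\kappa).$$
Let $\mathcal Q$ consist of $P_\omega$ and the differences $P_{\xi+1}-P_\xi$ for $\omega\le\xi<\mu$. Apply the last inequality with $y=P_{\xi+1}x$ and $P=P_\xi$. Since $\|P_\xi x\|$ is nondecreasing in $\xi$, summation gives
$$\kappa'\sum_{Q\in\mathcal Q}\|Qx\|^p\le\|x\|^p .$$
By continuity and transfinite induction on $\xi$, every $P_\xi x$ lies in the closed span of $\{Qx:Q\in\mathcal Q\}$. In particular, $x$ does.

Each range $QX$ has density character less than $\mu$. By induction, it has summable coordinates $(e_{Q,\gamma},X_{Q,\gamma})$ with exponent $p$. The functionals $(\kappa')^{1/p}\,e_{Q,\gamma}\circ Q$ and the subspaces $X_{Q,\gamma}$ then satisfy Definition 17 for $X$. ∎
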